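\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem,float}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\K}{\mathcal{K}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Zarankiewicz numbers far below the triple system threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Zarankiewicz number $Z_{2,2}(m,n)$ is the largest total degree of a linear hypergraph with $m$ vertices and $n$ edges. For large $m$, Chen, Horsley and Mammoliti found it for all $n\geq\binom m2/6+O(m)$ and for most $n$ of order $m^2$. We give an exact formula for large $m$ and all $n\geq m^{2-\varepsilon}$, where $\varepsilon>0$ is an absolute constant. The formula has a closed form outside short windows. Inside them it is the solution of a finite extremal problem, which we solve for all $n\geq\binom m2/15$. The main tool is a polynomial version of Wilson's existence theorem. In particular, we prove that a Steiner system $S(2,k,m)$ exists for every admissible $m\geq k^C$, where $C$ is an absolute constant.
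\end{abstract}

\begin{center}
{\small\textbf{Keywords:} Zarankiewicz number; linear hypergraph; Steiner system; clique decomposition}
\end{center}

\section{Introduction}

A \emph{hypergraph} has a finite set of vertices and a multiset of edges, which are nonempty sets of vertices. Its \emph{total degree} is the sum of the sizes of its edges, and it is a \emph{$k$-hypergraph} if all these sizes equal $k$. It is \emph{linear} if no pair of vertices lies in two edges. A \emph{linear $k$-space} is a $k$-hypergraph in which every pair of vertices lies in exactly one edge.

The Zarankiewicz number $Z_{2,2}(m,n)$ is the largest number of edges in a bipartite graph with parts of sizes $m$ and $n$ and no $4$-cycle. Equivalently, it is the largest total degree of a linear hypergraph with $m$ vertices and $n$ edges. Its behaviour changes at each \emph{linear $k$-space threshold} $n=\binom m2/\binom k2$. Building on work of \v{C}ul\'{\i}k \cite{Cul} and Guy \cite{Guy}, Chen, Horsley and Mammoliti \cite{CHM2} determined it for all $n\geq\frac16\binom m2+\frac m3+40$ when $m$ is large. This range contains the triple system threshold $k=3$, and they proposed the thresholds with $k\geq4$ for further study.

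For $n<\frac14m(m-1)$, define integers $k\geq3$, $r$, $\alpha$ and $\beta$ by
\[
\frac{m(m-1)}{k^2}\leq n<\frac{m(m-1)}{(k-1)^2},\qquad m-1=(k-1)r+\alpha,\quad 0\leq\alpha\leq k-2,\quad \beta=k-1-\alpha.
\]
Let $U$ be the least of
\[
U^-=\tfrac1k\tbinom m2+\tfrac{k+1}2n,\qquad U^+=\tfrac1{k-1}\tbinom m2+\tfrac k2n,\qquad U^0=\frac{k(k-1)U^-+\beta mr}{k(k-1)+\beta}.
\]
These are upper bounds on $Z_{2,2}(m,n)$. The first two are due to Roman \cite{Rom} and the third to Chen, Horsley and Mammoliti \cite{CHM1}. We locate $n$ by means of the integers
\[
L^-=k(U^--mr),\qquad L^+=(k-1)\left(m\left\lceil\tfrac{m-1}{k-1}\right\rceil-U^+\right).
\]
For fixed $m$ and $k$ these are linear functions of $n$, and we write $n^-$ and $n^+$ for their zeros.

\begin{theorem}\label{T:main}
There are absolute constants $\varepsilon>0$ and $m_0$ such that the following hold whenever $m>m_0$ and $m^{2-\varepsilon}\leq n<\frac14m(m-1)$.
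\begin{itemize}[nosep]
\item[\textup{(i)}] $Z_{2,2}(m,n)=\lfloor U\rfloor$ unless $n$ is within $3k^2$ of $n^-$ or $n^+$.
\item[\textup{(ii)}] In all cases $Z_{2,2}(m,n)$ is the largest integer that is feasible in the sense of Definition~\ref{D:feasible}.
\item[\textup{(iii)}] In all cases $U-3k<Z_{2,2}(m,n)\leq U$.
\end{itemize}
\end{theorem}

Within the two windows in (i), feasibility is a question about hypergraphs with $O(k^4)$ vertices, however large $m$ is. Some such question must remain, because determining all the values in the windows would decide which projective planes exist \cite{CHM1}. The error term in (iii) has the correct order (Lemma~\ref{L:sharp}). Our second result makes (ii) explicit down to the linear $6$-space threshold.

\begin{theorem}\label{T:explicit}
For sufficiently large $m$ and $\frac1{15}\binom m2\leq n<\frac19m(m-1)$, we have $Z_{2,2}(m,n)=\lfloor U\rfloor-\delta$, where $\delta=2$ for the starred entries of Table~\ref{Tab:main}, $\delta=1$ for its other entries, and $\delta=0$ otherwise.
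\end{theorem}

\begin{table}[H]
\centering\small
\begin{tabular}{c|c|c|p{12.5cm}}
$k$&$\alpha$&&values\\ \hline\hline
4&0&$L^+$&$-18$, $-15$, $-12$, $-9$, $-6$, $-3$, 3, 6, $9^*$, $12^*$, 18, 21, 24, 30, 33, 36\\
4&1&$L^-$&5, 10, 14, 19\\
4&2&$L^+$&18\\ \hline
5&0&$L^+$&$-44$, $-40$, $-34$, $-32$, $-30$, $-24$, $-22$, $-20$, $-14$, $-12$, $-10$, $-4$, $-2$, $6^*$, $8^*$, $10^*$, $16^*$, $18^*$, $20^*$, 26, $28^*$, $30^*$, $36^*$, 38, $40^*$, $46^*$, 48, $50^*$, 56, 58, 60, 66, 68, 70, 76, 78, 80, 86, 90\\
5&1&$L^-$&6, 13, 18, 20, 23, 25, 30, 31, 35, 36, 41, 46, 53, 58\\
5&2&$L^-$&6, 11, 23, 28, 33\\
5&2&$L^+$&7, 29, 39, 47, 55\\
5&3&$L^+$&6, 8, 10, 16, 20, $28^*$, 30, 36, 38, 40, 48, 50, 56, 58, 66, 70, 76, 80\\ \hline
6&0&$L^+$&$-110$, $-95$, $-90$, $-80$, $-75$, $-65$, $-60^*$, $-50^*$, $-45^*$, $-35^*$, $-30^*$, $-20^*$, $-15$, $-5$\\
6&2&$L^+$&42\\
6&3&$L^+$&9, 44, 54, 59, 84, 89, 99, 104, 114\\
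6&4&$L^+$&10, 15, 25, 30, 45, 55, 60, $70^*$, $75^*$, 85, 90, 100, 105, 115, 135, 145, 150
\end{tabular}
\caption{The exceptions in Theorem~\ref{T:explicit}}\label{Tab:main}
\end{table}

Apart from \cite{CHM2}, the closest earlier work is \cite{CHM1}. It shows that, for fixed $k$ and large $m$, we have $Z_{2,2}(m,n)=\lfloor U\rfloor$ outside windows of length $O(k^2)$ about $n^-$ and $n^+$, and it gives a similar result for $Z_{2,t}$. Theorem~\ref{T:main} treats these windows and allows $k$ to grow as a power of $m$. Exact values arising from finite geometries can be found in \cite{DHS}, and recent refinements of Roman's bounds in \cite{DGH,Sad}.

As in \cite{CHM1,CHM2}, we construct a sparse hypergraph and decompose the remaining pairs into cliques. The decomposition theorems used there, such as that of \cite{GKLMO}, concern a fixed clique size, so we need a new one. A graph is \emph{$K_k$-divisible} if $k-1$ divides each degree and $\binom k2$ divides the number of edges.

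\begin{theorem}\label{T:decomp}
There is an absolute constant $C$ such that, for all $k\geq3$ and $m\geq k^C$, every $K_k$-divisible graph of order $m$ and minimum degree at least $m-m^{0.9}$ has an edge decomposition into copies of $K_k$. In particular, a linear $k$-space on $m\geq k^C$ vertices exists if and only if $K_m$ is $K_k$-divisible.
\end{theorem}

Wilson \cite{Wil} proved the last assertion for $m$ sufficiently large in terms of $k$. The proof of Keevash \cite{Kee2}, which applies to designs of every strength, gives a bound of the form $\exp(k^{O(1)})$. We know of no earlier polynomial bound.

\section{Preliminaries and upper bounds}

The \emph{defect} of a hypergraph is the graph formed by the pairs of vertices that lie in no edge. The \emph{dual} is obtained by exchanging the roles of vertices and edges, and this preserves linearity. With each integer $z$, regarded as a possible total degree, we associate the integers
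\[
a=k(U^--z),\qquad b=(k-1)(U^+-z),\qquad \sigma=(k(k-1)+\beta)(U^0-z),\qquad x=z-mr.
\]
So $z\leq U$ if and only if $a,b,\sigma\geq0$. Direct calculation gives
\begin{gather}
b-a=z-kn,\qquad kb-(k-1)a=\tbinom m2-\tbinom k2n,\label{E:ab}\\
\sigma=(k-1)a-\beta x=(k+1)b-\alpha(m-x),\label{E:sigma}\\
L^-=a+kx,\qquad L^+=\begin{cases}(k-1)(m-x)-b&\text{if }\alpha\neq0,\\ kb-(k-1)a&\text{if }\alpha=0.\end{cases}\label{E:L}
\end{gather}
If $\alpha=0$, then $U^0=U^+$ and $x=a-\frac{k+1}{k-1}b$.

A \emph{core} is a linear hypergraph with no edge of size $k$, in which some edges of size $2$ may be \emph{marked}. A marked edge has \emph{weight} $1$ and \emph{cost} $(1,1)$. An unmarked edge of size $k+w$ has weight $w$ and cost $(\frac12w(w-1),\frac12w(w+1))$. The cost of a core is the sum of the costs of its edges. The weight of a vertex is the sum of the weights of the edges containing it, and is congruent modulo $k-1$ to its number of neighbours. A core is \emph{divisible} if $k-1$ divides every vertex weight. By considering one edge at a time we see that, in a core of cost $(a,b)$ with $u$ unmarked edges,
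\begin{itemize}[nosep]
\item[(C1)] the sizes of the unmarked edges sum to $ku+b-a$;
\item[(C2)] exactly $\binom k2u+kb-(k-1)a$ pairs are covered;
\item[(C3)] the vertex weights sum to $(k+1)b-(k-1)a$.
\end{itemize}

A linear hypergraph $J$ has \emph{sign} $+$ if all its edges have size greater than $k$, and sign $-$ if all have size less than $k$. Write $|E|=k\pm j_E$ accordingly, and let $j(v)=\sum_{E\ni v}j_E$. The \emph{price} of $J$ is $\sum_E\binom{j_E+1}2$. Given $\rho\in\{1,\ldots,k-1\}$, the \emph{value} of a vertex $v$ is $\lfloor(j(v)+k-1-\rho)/(k-1)\rfloor$, and the value of $J$ is the sum of the values of its vertices. Let $f^\pm_\rho(c)$ be the greatest value of a hypergraph with sign $\pm$ and price at most $c$. A vertex has value at most $j(v)/\rho$, and $j(k\pm j)\leq(k\pm1)\binom{j+1}2$. Hence
\begin{equation}\label{E:fUpper}
f^\pm_\rho(c)\leq(k\pm1)c/\rho.
\end{equation}

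\begin{definition}\label{D:feasible}
An integer $z\leq U$ is \emph{feasible} if either
\begin{itemize}[nosep]
\item $\alpha\neq0$, $x\leq f^-_\beta(a)$ and $m-x\leq f^+_\alpha(b)$; or
\item $\alpha=0$ and there is a divisible core of cost $(a,b)$.
\end{itemize}
\end{definition}

\begin{lemma}\label{L:upper}
The total degree $z$ of a linear hypergraph $H$ with $m$ vertices and $n$ edges is feasible. Also, the cost $(a,b)$ of any divisible core satisfies
\begin{equation}\label{E:div}
-f^+_{k-1}(b)\leq a-\tfrac{k+1}{k-1}b\leq f^-_{k-1}(a).
\end{equation}
\end{lemma}

\begin{proof}
In a core of cost $(a,b)$, the edges of negative weight form a hypergraph with sign $-$ and price at most $a$. The edges of positive weight form one with sign $+$ and price at most $b$, once each marked edge is enlarged to size $k+1$ using new vertices. If $j^-$ and $j^+$ denote the function $j$ in these two hypergraphs, then the vertex weights satisfy $-j^-(v)\leq w(v)\leq j^+(v)$. For a divisible core, dividing by $k-1$ and summing gives \eqref{E:div}, by (C3).

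Now form a core from $H$ by deleting the edges of size $k$ and adding the edges of the defect as marked edges. By (C1), (C2) and \eqref{E:ab}, its cost is the pair $(a,b)$ associated with $z$. The integers $e(v)=\deg_H(v)-r$ sum to $x$ and satisfy $w(v)=\alpha-(k-1)e(v)$. Thus
\[
e(v)\leq\frac{j^-(v)+k-1-\beta}{k-1},\qquad 1-e(v)\leq\frac{j^+(v)+k-1-\alpha}{k-1}.
\]
Taking floors and summing gives $x\leq f^-_\beta(a)$ and, if $\alpha\neq0$, also $m-x\leq f^+_\alpha(b)$. Finally $a,b\geq0$, and $\sigma\geq0$ by \eqref{E:sigma} and \eqref{E:fUpper}, so $z\leq U$.
\end{proof}

\begin{lemma}\label{L:pairs}
If $1\leq X\leq f^-_\rho(c)$, then $\rho X\leq\binom X2+c$. If $k=6$, then also $3\rho X\leq\binom X2+6c$.
\end{lemma}

\begin{proof}
In an optimal hypergraph choose at most $X$ vertices with total value at least $X$, and let $t_E$ of them lie in $E$. Then $\sum j_Et_E\geq\rho X$ and $\sum\binom{t_E}2\leq\binom X2$. Now use $jt\leq\binom t2+\binom{j+1}2$, which holds for all integers, and $3jt\leq\binom t2+6\binom{j+1}2$, which holds for $j\geq1$ and $0\leq t\leq6-j$.
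\end{proof}

\begin{lemma}\label{L:sharp}
For each $k\geq3$ and each large $m\equiv2\pmod{k-1}$, some $n$ in the range belonging to $k$ has $Z_{2,2}(m,n)<U-\frac k2+4$.
\end{lemma}

\begin{proof}
Here $\beta=k-2$. Choose $n$ so that $\frac32k(k+1)\leq L^-<2k(k+1)$. Then $U=U^0>mr+L^-/(k+1)$. Let $z=Z_{2,2}(m,n)$. If $x<k-2$, then $U-z>\frac k2$. Otherwise Lemmas~\ref{L:upper} and~\ref{L:pairs} give $a\geq\binom{k-1}2$. Since $x=(L^--a)/k$, it follows that $U-z>\frac ak-2>\frac k2-4$.
\end{proof}

\section{Decompositions into large cliques}

This section proves Theorem~\ref{T:decomp}, and its notation is independent of that above. We call the edges of a $k$-hypergraph \emph{blocks}. We split most of the vertices into $k$ groups, cover all the edges that do not join two groups, and finish by modifying an algebraic decomposition of the complete $k$-partite graph.

Modifying an algebraic template is an idea used by Keevash \cite{Kee1}, and by Chetwynd and H\"aggkvist and Bartlett to complete sparse Latin squares (see \cite{Bar}). Like Bartlett, we pass through improper objects in the spirit of Jacobson and Matthews \cite{JM}. For fixed $k$, a result stronger than Lemma~\ref{L:partite} was proved in \cite{BKLOT}. What matters here is that all our losses are polynomial in $k$.

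\subsection*{Prescribing degrees}

\begin{lemma}\label{L:slots}
Let $F$ be a graph of maximum degree at most $\Delta$. Consider a family of \emph{frames}, each consisting of at most $k$ positions. In each frame some positions may hold distinct fixed vertices, and the others are \emph{slots}. The slots are partitioned into classes of size greater than $2k^3\Delta^2$, and each class is given a multiset of vertices of its own size. Suppose each vertex occurs at most $\Delta$ times in total in the fixed positions and the multisets.

Then each multiset can be distributed over its class so that every frame holds distinct vertices, and no pair in a frame that involves a slot is an edge of $F$ or lies in another frame.
\end{lemma}

\begin{proof}
Choose a distribution with the fewest pairs of equal vertices within frames and, subject to this, the fewest pairs violating the last condition. Suppose a slot in a frame $A$ belongs to a pair of either kind. Call two vertices close if they are equal, adjacent in $F$, or together in a frame. At most $2k^2\Delta$ vertices are close to a vertex of $A$, and they occur in at most $2k^2\Delta^2$ frames. So some slot of the same class lies in a frame containing none of them. Swap the contents of the two slots. This creates no equal pair and destroys any that involve these slots, so the chosen distribution had no equal pairs. But then the swap destroys a violation and creates none, a contradiction.
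\end{proof}

\subsection*{Approximate decompositions}

We use Ingham's theorem \cite{Ing} in the weak form that the least prime not below $y$ is $y+O(y^{2/3})$. For a prime $t\geq\ell$, the \emph{transversal design} $\mathrm{TD}(\ell,t)$ has the groups $\{i\}\times\mathbb Z_t$ for $0\leq i<\ell$, and the edges $\{(i,u+iy):0\leq i<\ell\}$ for $u,y\in\mathbb Z_t$. Each pair from distinct groups lies in exactly one edge. The edges with a given $y$ partition the vertices and form a \emph{parallel class}.

\begin{lemma}\label{L:approx}
The following hold for $k\geq3$, with absolute implied constants.
\begin{itemize}[nosep]
\item[\textup{(i)}] For every $v$ there is a linear $k$-hypergraph on $v$ vertices whose defect has maximum degree $O(k^2v^{2/3})$.
\item[\textup{(ii)}] Let $G$ and $W$ be disjoint sets with $|G|=g\geq k^{10}$ and $|W|\leq g/(4k)$. There is a linear $k$-hypergraph on $G\cup W$ in which each block has at most one vertex in $W$, and the uncovered pairs not inside $W$ form a graph of maximum degree $O(k^2g^{5/6})$.
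\end{itemize}
\end{lemma}

\begin{proof}
(i) If $v\leq k^2$, take no blocks. Otherwise let $t$ be the least prime not below $v/k$. From $\mathrm{TD}(k,t)$ delete $kt-v$ vertices, spread evenly over the groups, and all blocks through them. Each remaining vertex loses $O(k^2v^{2/3})$ neighbours. Repeat inside each group. The groups have size at most $v/2$, so the losses are bounded by a geometric series.

(ii) Choose a prime $h$ such that $\ell=(k-1)h$ lies between $\sqrt g/4$ and $\sqrt g/2$, and let $t$ be the least prime not below $g/\ell$. Partition $W$ into at most $|W|/h+h\leq t$ sets of size $h$ or $1$. Assign these sets to distinct parallel classes of $\mathrm{TD}(\ell,t)$, and assign the empty set to the other classes.

Consider an edge $E$ in a class with assigned set $W'$. If $|W'|\leq1$, apply (i) to $E\cup W'$. If $|W'|=h$, place a $\mathrm{TD}(k,h)$ on $E\cup W'$ with $W'$ as one group, and apply (i) to its other groups. Ignoring pairs inside $W$, each vertex now lies in at most $t+O(tk^2\ell^{2/3})=O(k^2g^{5/6})$ uncovered pairs. Finally delete $\ell t-g=O(g^{5/6})$ vertices outside $W$ and the blocks through them.
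\end{proof}

\subsection*{Conventions}

Let $d$ be a large absolute constant, let $C$ be large in terms of $d$, and let $m\geq k^C$. Choose a prime $p>k$ such that $g=p^d$ satisfies
\[
g/(8k)\leq m-kg\leq g/(4k).
\]
This confines $p$ to an interval near $(m/k)^{1/d}$ of relative length at least $1/(20dk^2)$. So $p$ exists by Ingham's theorem, and we may assume it is large.

A quantity is \emph{small} if it is at most $p^{O(1)}m^{0.9}$, and a graph is \emph{sparse} if its maximum degree is small. Only finitely many implied exponents occur below, and none depends on $d$. Since $p\leq m^{1/d}$, we can therefore fix $d$ so that every small quantity we meet is less than $g/p^{10}$.

Several rounds of the proof are greedy, and all are controlled in the same way. The number of steps in a round is at most $g$ times a small number, and each step \emph{uses} $p^{O(1)}$ sets of size at most $p+1$. The \emph{load} of a point is the number of used sets containing it. Loads are small when the round begins. Hence there is a small threshold that at most $g/p^{10}$ loads can exceed during the round, and a point is \emph{heavy} once its load exceeds this threshold. Each step has certain designated \emph{roots}, and we insist that the sets it uses contain no heavy point other than a root. Provided each point is a root in a small number of steps, all loads then stay small.

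\begin{lemma}\label{L:random}
Let $F$ be a sparse graph on at most $m$ vertices, which are partitioned into parts of size at least $m/(9k^2)$. Given at most $m^3$ matchings on these vertices, there is a permutation preserving each part under which the image of every matching has a small number of edges in $F$.
\end{lemma}

\begin{proof}
Let $\Delta\geq m^{0.9}$ be a small integer bounding the degrees of $F$, and let $s=100k^2\Delta$. Permute the parts independently at random. Exposing images one vertex at a time shows that $s$ given disjoint edges all map into $F$ with probability at most $(18k^2\Delta/m)^s$. So the image of a given matching has at least $s$ edges in $F$ with probability at most $(em/(2s))^s(18k^2\Delta/m)^s\leq4^{-s}$. Take a union bound.
\end{proof}

\subsection*{Completing a multipartite decomposition}

Let $T$ be the complete $k$-partite graph with groups $G_1,\ldots,G_k$ of size $g$. A subgraph of $T$ is \emph{balanced} if each vertex has equally many neighbours in all the groups other than its own. A \emph{transversal} is a set with one vertex in each group.

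\begin{lemma}\label{L:partite}
If $F$ is a sparse balanced subgraph of $T$, then $T-F$ has a $K_k$-decomposition.
\end{lemma}

\begin{proof}
Fix a subspace $S$ of codimension $2$ in $\mathrm{PG}(d+1,p)$. The hyperplanes through $S$ partition the other points into $p+1$ classes of size $g$. Identify $G_1,\ldots,G_k$ with $k$ of these classes. By a \emph{line} we mean a projective line missing $S$. A line meets every class once, and two points in different classes lie on a unique line. So the transversals cut out by the lines, which we call their blocks, decompose $T$. The sets that we use will be lines, and we keep track of loads in all $p+1$ classes.

The pairs lying in the blocks of the lines through a given point, and not containing that point, split into $k$ matchings. By Lemma~\ref{L:random} we may therefore choose the identification so that each point is on a small number of lines containing an edge of $F$. Use all lines containing an edge of $F$, and discard their blocks. The edges of $T-F$ now uncovered form a sparse balanced graph $A$. We cover it in three rounds. No line is used twice, but a used line keeps its block unless we say otherwise.

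\smallskip\noindent\textbf{Round 1: correcting the degrees.}
Suppose that in $A$ the vertex $v$ has $\mu(v)$ neighbours in each other group. The sum of $\mu$ is the same over every group, so there is a list of transversals in which each $v$ occurs $\mu(v)$ times.

Take each transversal $Q$ on the list in turn, with its vertices as roots. Choose $k-1$ lines independently and uniformly at random. Form a $k\times k$ array whose rows are $Q$ and the blocks of these lines, and whose columns correspond to the groups. The $k$ cyclic diagonals of the array are transversals, each with one entry from every row. This step uses the $k-1$ chosen lines and the $k\binom k2$ lines joining two entries of a diagonal.

Each of these lines is uniformly distributed, either among all lines or among the lines through a vertex of $Q$. So it is already used with probability at most $p^{-10}$, and it contains a heavy point outside $Q$ with probability at most $p^{-10}$. Any two of them coincide with probability at most $1/g$. Indeed, two joining lines involve at most two entries from each row, so their entries outside $Q$ are independent and uniform, and one such entry belongs to only one of the two pairs. Also, a joining line has an end that is independent of any given chosen line. Hence we can make the choice so that none of these events occurs. Discard the blocks of the $k-1$ chosen lines, add their edges to $A$, and add the $k$ diagonals as new blocks.

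Let $B$ be the graph formed by all the diagonals. The current multiset of blocks covers the pairs with multiplicities $T-F-A+B$. The graphs $A$ and $B$ are sparse and edge-disjoint, and each vertex has as many neighbours in $A$ as in $B$ within each group. The edges of $B$ lie on distinct used lines whose blocks are intact.

\smallskip\noindent\textbf{Round 2: reducing to quadrilaterals.}
For each $i<j$, direct the edges of $A$ between $G_i$ and $G_j$ towards $G_j$, and those of $B$ towards $G_i$. The resulting digraph decomposes into directed cycles $v_1\ldots v_{2t}$ with $t\geq2$. For each cycle introduce vertices $v_1^*,\ldots,v_{2t}^*$, with $v_h^*$ to be placed in whichever of $G_i,G_j$ does not contain $v_h$. With subscripts modulo $2t$, consider the directed quadrilaterals
\[
v_hv_{h+1}v_{h+1}^*v_h^*\quad(1\leq h\leq2t),\qquad v_h^*v_{h+1}^*v_{2t-h}^*v_{2t+1-h}^*\quad(1\leq h\leq t-1).
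\]
They traverse the cycle once and each of their other edges once in each direction. Each new vertex has at most four neighbours and lies in at most four quadrilaterals.

Place the new vertices one at a time. A step uses the lines joining the new vertex to its neighbours already placed, which are the roots. We require that these lines be unused and contain no heavy point except for roots. We also require that the new vertex differ from the placed vertices at distance two from it, and that the placed vertices of each quadrilateral be projectively independent. These conditions exclude $O(g/p^{10})$ choices. A point is chosen only when it is not heavy, and its load then increases, so each point is a root in a small number of steps.

Count an edge positively when it is traversed from $G_i$ to $G_j$, and negatively otherwise. We have now written $A-B$ as a sum of expressions
\begin{equation}\label{E:switch}
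uv'+u'v-uv-u'v',
\end{equation}
where $u,u'\in G_i$ and $v,v'\in G_j$ are four independent points. The negative edges of all these expressions lie on distinct used lines whose blocks are intact.

\smallskip\noindent\textbf{Round 3: switching.}
For distinct points $y,y'$ in one group and a point $y''$ in another, let $\K(y,y';y'')$ be the set of $2p$ lines through $y$ or $y'$ in the plane spanned by the three points. The $p$ lines through $y$ cover each point of this plane outside the span of $y,y'$ once, and so do those through $y'$. Thus exchanging $y$ and $y'$ in the $2p$ corresponding blocks does not change the pairs they cover.

Take each expression \eqref{E:switch} in turn. For a point $y\in G_j$ outside the span of $u,u',v,v'$, let
\[
\K_0=\K(u,u';y),\qquad\K_1=\K(y,v;u),\qquad\K_2=\K(y,v';u').
\]
The five points are independent. Therefore $\K_0$ shares only the line $uy$ with $\K_1$ and only the line $u'y$ with $\K_2$, while $\K_1$ and $\K_2$ are disjoint. Exchange $y$ and $v$ in the blocks of $\K_1$, and exchange $y$ and $v'$ in those of $\K_2$. This changes no multiplicity. Now there is a set $Y$ such that the blocks of $\K_0$ through $u$ join $u$ to $Y\cup\{v\}$, and those through $u'$ join $u'$ to $Y\cup\{v'\}$. Exchanging $u$ and $u'$ in these $2p$ blocks changes the multiplicities by exactly \eqref{E:switch}.

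This step alters the blocks of the lines $uv$ and $u'v'$, which no other step alters, and it uses all the other lines of $\K_0\cup\K_1\cup\K_2$. We take the points of $uv$ and $u'v'$ as roots. Each point is then a root in a small number of steps, because loads were small after Round~2.

It remains to choose $y$. Each of the three planes is spanned by $y$ and a fixed projective line, namely $uu'$, $uv$ or $u'v'$. A given point off that projective line lies in the plane for at most $p$ choices of $y$. Every line we wish to use passes through a root, and a small number of used lines pass through roots. So heavy points, used lines and the span of $u,u',v,v'$ together exclude $O(g/p^9)$ choices, and a suitable $y$ exists.

At the end we have a multiset of transversals covering the pairs with multiplicities $T-F$. This is the required decomposition.
\end{proof}

\subsection*{Proof of Theorem~\ref{T:decomp}}

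\begin{proof}
Let $\Gamma$ be the given graph and $F$ its complement. Partition the vertices into groups $G_1,\ldots,G_k$ of size $g$ and a set $W$, so that $m/(9k^2)\leq|W|\leq g/(4k)$. Apply Lemma~\ref{L:approx}(i) to $W$ and Lemma~\ref{L:approx}(ii) to each $G_i\cup W$, and call the resulting blocks \emph{original}. Discard those that contain an edge of $F$. By Lemma~\ref{L:random}, applied as in the last proof, we may assume that each vertex lies in a small number of discarded blocks. So the uncovered edges of $\Gamma-T$ form a sparse graph.

We cover them in three greedy rounds, in which the used sets are the blocks added or discarded. Throughout, the current blocks are edge-disjoint cliques of $\Gamma$, so the graph of uncovered edges is $K_k$-divisible.

\smallskip\noindent\textbf{Round 1: edges inside $W$.}
Extend each uncovered edge $ww'$ in $W$ to a block by choosing, one at a time, $k-2$ vertices in distinct groups. Each new pair must lie in $\Gamma$ and in no block added earlier. Discard any original block containing a new pair. Such a block has only one vertex in $W$, so no edge inside $W$ becomes uncovered. The roots are $w$ and $w'$. Each other heavy vertex excludes at most $2k$ choices, and the remaining conditions exclude a small number, so the round succeeds.

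\smallskip\noindent\textbf{Round 2: edges leaving $W$.}
For each $w\in W$, partition the vertices joined to $w$ by uncovered edges into sets $X$ of size $k-1$. Treat each $X$ in turn, with $X\cup\{w\}$ as the roots. For each $i$, discard $k$ original blocks through $w$ that meet $G_i$. Choose these $k^2$ blocks one at a time, so that every edge of $T$ from the next block to $X$ or to an earlier one is an uncovered edge of $\Gamma$. There are always at least $g/(2k)$ candidates, disjoint apart from $w$, and only $O(g/p^{10})$ vertices must be avoided.

Apart from $w$, these blocks and $X$ contain $(k^2+1)(k-1)$ vertices, of which each group has between $k(k-1)$ and $k^2-1$. List them group by group and deal them cyclically into $k^2+1$ sets. Each set receives $k-1$ vertices from distinct groups. By permuting within groups we can put the vertices of $X$ into distinct sets. Add $w$ to each set and take the results as new blocks.

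\smallskip\noindent\textbf{Round 3: edges inside groups.}
Extend each uncovered edge inside a group, with its ends as roots, by $k-2$ vertices from distinct other groups, using only uncovered edges of $\Gamma$. Again only $O(g/p^{10})$ choices of each vertex are excluded.

\smallskip\noindent\textbf{Balancing.}
The uncovered graph is now $T-F_1$ for some sparse $F_1\subseteq T$, and $F_1$ is $K_k$-divisible because $T$ is. Let $\Delta\geq m^{0.9}$ be a small integer bounding its degrees, and let $\Lambda=k^{C_0}\Delta$ for a sufficiently large absolute integer $C_0$. We will discard $g\Lambda$ blocks inside each group and give each of their edges a \emph{label}. An edge in $G_j$ with label $l\neq j$ will be covered by a new block with two vertices in $G_j$, none in $G_l$, and one in each other group. The aim is to make the uncovered graph balanced.

The blocks meeting $W$ cover at most $k|W|\leq g/4$ pairs at each vertex of $G_i$, so at least $g^2/(2k^2)$ current blocks lie inside $G_i$. Discard $g\Lambda$ of them in turn, avoiding vertices that are already in $4k^3\Lambda$ of those chosen. This is possible because there are at most $g/(4k^2)$ such vertices, each in at most $g$ blocks.

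We next decide how many edges in $G_i$ receive the label $l$. Let $F_1$ have $e_{il}$ edges between $G_i$ and $G_l$, and put
\[
\bar e=|E(F_1)|/\tbinom k2,\qquad \tau_i=\bar e-\tfrac1{k-1}\textstyle\sum_{l\neq i}e_{il},\qquad M_{il}=kg\Lambda+e_{il}-\bar e+\tau_i+\tau_l.
\]
These are integers by divisibility. We have $\sum_i\tau_i=0$, $\sum_{i<l}M_{il}=k\binom k2g\Lambda$ and $M_{il}=kg\Lambda+O(g\Delta)$. Split each $M_{il}$ as evenly as possible into integers $N_{il}+N_{li}$. Then move units from $N_{il}$ to $N_{li}$ whenever row $i$ has sum above $\binom k2g\Lambda$ and row $l$ has sum below it. This gives
\[
\textstyle\sum_{l\neq i}N_{il}=\binom k2g\Lambda,\qquad N_{il}=\frac12kg\Lambda+O(k^2g\Delta)\geq g\Lambda,\qquad \sum_{l\neq i}(N_{il}-N_{li})=\tau_i,
\]
where the last equation holds because $\sum_{l\neq i}M_{il}=k(k-1)g\Lambda-\tau_i$.

For $v\in G_i$ and $l\neq i$, let $\lambda_v(l)$ count the edges at $v$ with label $l$, and let $\bar\lambda_v$ be its mean over $l$. If labels are chosen uniformly and independently, then $\lambda_v(l)$ has variance at most $4k^3\Lambda\leq\Delta^2$. So some labelling has $\sum_{v\in G_i}\sum_l|\lambda_v(l)-\bar\lambda_v|\leq kg\Delta$. In it each label occurs $\frac12kg\Lambda+O(kg\Delta)$ times. By changing $O(k^3g\Delta)$ labels we make label $l$ occur exactly $N_{il}$ times, while keeping the double sum $O(k^3g\Delta)$.

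Let $\delta_v(l)$ be the number of $F_1$-neighbours of $v$ in $G_l$ minus $\lambda_v(l)$. Its mean $\bar\delta_v$ over $l\neq i$ is an integer. In a multidigraph, call outdegree minus indegree the \emph{divergence}. Choose a multidigraph $D_v$ on $\{1,\ldots,k\}\setminus\{i\}$ with divergence $\bar\delta_v-\delta_v(l)$ at each $l$ and with at most $\sum_l|\bar\delta_v-\delta_v(l)|$ arcs. The $D_v$ with $v\in G_i$ have $O(k^3g\Delta)<g\Lambda$ arcs in total. So we can remove them all from the multidigraph $D$ that has $N_{jl}$ arcs from $j$ to $l$ for all distinct $j,l\neq i$. The divergence of $D$ at $l$ is $\tau_l-N_{li}+N_{il}$, and
\[
\tau_l-N_{li}+N_{il}+\textstyle\sum_{v\in G_i}\delta_v(l)=\tau_l+e_{il}-M_{il}=\bar e-kg\Lambda-\tau_i
\]
does not depend on $l$. Hence what remains of $D$ has constant divergence, which must be zero. Decompose it into directed cycles and share these evenly among the $D_v$. Now the $D_v$ with $v\in G_i$ partition $D$, their divergences are unchanged, and each has a small number of arcs.

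For each edge in $G_j$ with label $l$, form a frame with the ends of the edge fixed and with one slot of class $(i,j,l)$ for each $i\neq j,l$. The multiset of this class contains each $v\in G_i$ once for every arc of $D_v$ from $j$ to $l$. Each vertex occurs at most $k^{O(1)}\Lambda$ times and each class has $N_{jl}\geq g\Lambda$ slots. As $\Lambda$ is small, Lemma~\ref{L:slots} applies with the graph $F_1$ and completes the frames to blocks.

The uncovered graph is now $T-F_2$ with $F_2$ sparse. If $v\in G_i$ lies in $\mu$ of the new blocks, then it gains $\mu-\lambda_v(l)+\bar\delta_v-\delta_v(l)$ neighbours in $G_l$. So it has $\mu+\bar\delta_v$ neighbours in $G_l$ in the graph $F_2$, for every $l\neq i$. Thus $F_2$ is balanced, and Lemma~\ref{L:partite} completes the decomposition.
\end{proof}

\section{Values of \texorpdfstring{$n$ above $m^{2-\varepsilon}$}{n in the polynomial range}}

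We return to the notation of Sections 1 and 2. We first locate the largest feasible integer and then show that it is achieved.

\subsection*{Finding feasible integers}

Let $P(c,\rho,s)$ be the largest number of edges in a linear $\rho$-hypergraph with $c$ vertices and maximum degree at most $s$. Taking the dual, and enlarging its edges to size $s$ with new vertices, shows that
\begin{equation}\label{E:fLower}
f^\pm_\rho(c)\geq P(c,\rho,k\pm1).
\end{equation}

\begin{lemma}\label{L:P}
Let $1\leq\rho\leq k-1$ and $s=k\pm1$. Then $P(c,\rho,s)\geq sc/\rho-s(2k-1)$ for all $c$, and $P(c,\rho,s)=\lfloor sc/\rho\rfloor$ if $c\geq\rho^2s$. In particular, the latter holds if $c\geq k^3$.
\end{lemma}

\begin{proof}
The sets $\{(i,u+iy):0\leq i<\rho\}$ with $u\in\mathbb Z_h$ and $0\leq y<s$ form an $s$-regular hypergraph on $\rho h$ vertices. It is linear if $h$ is a prime greater than $k$, or if $h\geq\rho s$. For the first assertion take disjoint copies with $h$ a prime between $k$ and $2k$.

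For the second write $c=\rho h+e$ with $0\leq e<\rho$, and add $\lfloor es/\rho\rfloor$ disjoint edges inside $\{0\}\times\mathbb Z_h$. At most $es$ vertices now have degree $s+1$. Replace each of them, in its edge with $y=0$, by one of $e$ new vertices, using no new vertex more than $s$ times.
\end{proof}

\begin{lemma}\label{L:core}
Let $a,b\geq0$ and $x=a-\frac{k+1}{k-1}b$ be integers. A divisible core of cost $(a,b)$ exists if there is a linear $(k-1)$-hypergraph with either
\begin{itemize}[nosep]
\item[\textup{(i)}] $a$ vertices, $x\geq0$ edges, and all degrees between $k-1-b$ and $k-1$; or
\item[\textup{(ii)}] $b$ vertices, $-x\geq0$ edges, and all degrees between $k+1-a$ and $k+1$.
\end{itemize}
In particular, it exists if $x\geq0$ and $a\geq k^3$, or if $x<0$ and $P(b,k-1,k+1)=\frac{k+1}{k-1}b$.
\end{lemma}

\begin{proof}
In (i), the amounts by which the degrees fall short of $k-1$ are at most $b$ and sum to $(k+1)b$. Make them up with edges of size $2$, dealt cyclically to $b$ new vertices. The dual of the result has $a$ edges of size $k-1$ and $b$ of size $k+1$, and its vertex weights are $0$ or $1-k$. In (ii) the shortfalls from $k+1$ sum to $(k-1)a$, and we argue in the same way with $a$ new vertices.

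If $x\geq0$ and $a\geq k^3$, delete $\frac{k+1}{k-1}b$ edges from the $(k-1)$-regular hypergraph given by Lemma~\ref{L:P}. When $b<k-1$ there are at most $k$ such edges, and we choose them greedily to be disjoint. In the last case, delete any $a$ edges from a $(k+1)$-regular hypergraph.
\end{proof}

\begin{lemma}\label{L:feasible}
Every integer $z\leq U-3k+1$ is feasible. If some integer $z\leq U$ is not feasible, then $n$ is within $3k^2$ of $n^-$ or $n^+$.
\end{lemma}

\begin{proof}
If $z\leq U-3k+1$, then $a\geq k(3k-1)\geq(k+1)(2k-1)$, $b\geq k-1$ and $\sigma\geq(k^2-1)(2k-1)$. By \eqref{E:sigma} and Lemma~\ref{L:P}, we have $x\leq P(a,\beta,k-1)$. Likewise $m-x\leq P(b,\alpha,k+1)$ if $\alpha\neq0$, and $-x\leq P(b,k-1,k+1)$ if $\alpha=0$. So $z$ is feasible by \eqref{E:fLower} or Lemma~\ref{L:core}.

If $z\leq U$ is not feasible, then the same results show that one of the following holds.
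\begin{itemize}[nosep]
\item $\alpha\neq0$, $a<\beta^2(k-1)$ and $0<x<\beta(k-1)^2$.
\item $\alpha\neq0$, $b<\alpha^2(k+1)$ and $0<m-x<\alpha(k+1)^2$.
\item $\alpha=0$, and either $b\leq a<k^3$ or $\frac{k-1}{k+1}a<b<k^3$.
\end{itemize}
By \eqref{E:L}, one of $|L^-|$ and $|L^+|$ is then at most $k^4$. Their slopes have absolute value at least $\binom k2\geq k^2/3$.
\end{proof}

\subsection*{Achieving a feasible integer}

Take $C\geq10$ to be an integer for which Theorem~\ref{T:decomp} holds, and let $q=(k+1)^{C+1}k(k-1)(k-2)+1$. Then $K_q$ has a $K_s$-decomposition for each $s\in\{k-1,k,k+1\}$. In this subsection we assume that $m\geq q^C$.

\begin{lemma}\label{L:mixed}
Let $\Gamma$ be a $K_k$-divisible graph of order $m$ whose complement has maximum degree at most $q$. If $h\binom q2\leq0.9\binom m2$, then $\Gamma$ decomposes into $h$ copies of $K_q$ and some copies of $K_k$.
\end{lemma}

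\begin{proof}
Choose integers $t(v)$ between $q$ and $2q$ so that $q-1$ divides each $\deg_\Gamma(v)-(k-1)t(v)$. By adding $(q-1)/(k-1)$ to fewer than $q$ of them, make the sum of these differences divisible by $q(q-1)$. Then $k$ divides $\sum t(v)$. Lemma~\ref{L:slots}, with a single class, gives edge-disjoint copies of $K_k$ in $\Gamma$ with $t(v)$ through each $v$. The remaining graph is $K_q$-divisible, and Theorem~\ref{T:decomp} decomposes it into at least $h$ copies of $K_q$. Decompose all but $h$ of these into copies of $K_k$.
\end{proof}

\begin{lemma}\label{L:achieve}
If $z>U-3k$ is feasible, then some linear hypergraph with $m$ vertices and $n$ edges has total degree $z$.
\end{lemma}

\begin{proof}
First suppose that $\alpha=0$ and $a,b\leq\sqrt m$. A divisible core of cost $(a,b)$ has at most $2(k+1)\sqrt m$ nonisolated vertices, so we may place it on $m$ vertices. If it has $u$ unmarked edges, then its defect is $K_k$-divisible with $\binom k2(n-u)$ edges, by (C2) and \eqref{E:ab}. Decompose the defect by Theorem~\ref{T:decomp} and delete the marked edges. The result has $n$ edges and, by (C1), total degree $z$.

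Otherwise choose a row of the following table in which $X\leq m/2$ if $\alpha\neq0$, and $X\leq0$ if $\alpha=0$.
\[
\begin{array}{c|c|cccccc}
\text{case}&\text{sign}&\rho&X&c&c'&s&s'\\ \hline
\text{any }\alpha&-&\beta&x&a&b&k-1&k+1\\
\alpha\neq0&+&\alpha&m-x&b&a&k+1&k-1\\
\alpha=0&+&k-1&-x&b&a&k+1&k-1
\end{array}
\]
In each row \eqref{E:sigma} gives
\begin{equation}\label{E:row}
s'c'=sc+(k-1-\rho)m-(k-1)X.
\end{equation}
If $\alpha\neq0$, then $sc-\rho X=\sigma\geq0$ and so $s'c'\geq m/2$. If $\alpha=0$, then $s'c'\geq sc$. In both cases $c'\geq\sqrt m/2$. Since $z>U-3k$, it follows that either $c<3k^2$, or $\alpha\neq0$ and $sc-\rho X<3k^3$. In particular $c\leq m$.

There is a hypergraph $J$ on $m$ vertices with the chosen sign, price exactly $c$, and value $X'\geq X$. If $c\leq k^3$, take one attaining $f^\pm_\rho(c)$ and add disjoint edges of size $s$ to bring the price up to $c$. It has at most $sc\leq2k^4$ nonisolated vertices. If $c>k^3$, take the one given by \eqref{E:fLower} and Lemma~\ref{L:P}, which has at most $sc/\rho+\rho\leq m$ vertices. In either case each vertex has at most $2k^4$ neighbours, and $\eta=\sum_E\binom{j_E}2\leq k^3$.

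Let $t_0(v)$ be the least nonnegative residue of $j(v)-\rho$ modulo $k-1$. We have $\sum_vj(v)=sc-s'\eta$, so \eqref{E:row} gives
\[
s'(c'-\eta)-\textstyle\sum_vt_0(v)=(k-1)(X'-X)\geq0.
\]
Put $M=\binom q2/\binom{s'}2$, and let $h\geq0$ be the least integer with $c'-hM\leq4m$. Then $s'(c'-hM-\eta)-\sum t_0(v)$ is still a nonnegative multiple of $k-1$, because $k-1$ divides $s'M$ and because $c'-hM>3m$ if $h>0$. Adding multiples of $k-1$ evenly to the $t_0(v)$, we obtain integers $0\leq t(v)\leq8k$ with $t(v)\equiv j(v)-\rho\pmod{k-1}$ and $\sum t(v)=s'(c'-hM-\eta)$. This sum is at least $\sqrt m/2$. So by Lemma~\ref{L:slots} we can add $c'-hM-\eta$ edges of size $s'$ to $J$, with $t(v)$ through each $v$, while preserving linearity.

We now have a core, with $u$ edges say, in which every vertex weight is congruent to $\alpha$ modulo $k-1$. A further $hM$ edges of size $s'$ would bring its cost to $(a,b)$. By (C2) and \eqref{E:ab}, its defect $\Gamma$ has $\binom k2(n-u-hM)+h\binom q2$ edges, and hence is $K_k$-divisible. By \eqref{E:ab}, the definition of $k$ and the bound $c\leq m$,
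\[
h\tbinom q2\leq\tbinom{s'}2c'\leq\tfrac23\tbinom m2+k^2m\leq0.9\tbinom m2.
\]
Apply Lemma~\ref{L:mixed} to $\Gamma$ and decompose each of the $h$ copies of $K_q$ into $M$ copies of $K_{s'}$. The resulting linear hypergraph has $n$ edges, and its edges of size other than $k$ have cost $(a,b)$. So its total degree is $kn+b-a=z$.
\end{proof}

\subsection*{Proof of Theorem~\ref{T:main}}

\begin{proof}
Let $\varepsilon=1/(2C(C+4))$. For large $m$ and $n\geq m^{2-\varepsilon}$ we have $k\leq m^\varepsilon$, so $q^C\leq k^{2C(C+4)}\leq m$. By Lemma~\ref{L:feasible}, the largest feasible integer exceeds $U-3k$, and it equals $\lfloor U\rfloor$ outside the two windows. By Lemmas~\ref{L:upper} and~\ref{L:achieve}, it equals $Z_{2,2}(m,n)$.
\end{proof}

\section{Values of \texorpdfstring{$n$}{n} above the linear 6-space threshold}

To prove Theorem~\ref{T:explicit} we decide feasibility for $k=4$, for $k=5$, and for $k=6$ with $n\geq\frac1{15}\binom m2$. Let $D_\rho(c)$ be the largest number of edges in a linear $\rho$-hypergraph on $c$ vertices. We have $D_2(c)=\binom c2$, and $D_3(c)$ is $\lfloor\frac c3\lfloor\frac{c-1}2\rfloor\rfloor$, less $1$ if $c\equiv5\pmod6$ \cite{Spe}. From \cite{BSSS} we take
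\[
D_4(4),\ldots,D_4(20)=1,1,1,2,2,3,5,6,9,13,14,15,20,20,22,25,30
\]
and $D_5(c)=2,6,12,21,21$ for $c=9,15,19,21,22$ respectively.

\begin{lemma}\label{L:smallP}
The following hold.
\begin{itemize}[nosep]
\item[\textup{(i)}] $P(c,1,s)=sc$, and $P(c,\rho,s)=\min\{D_\rho(c),\lfloor sc/\rho\rfloor\}$ for $\rho\in\{2,3\}$.
\item[\textup{(ii)}] $P(c,\rho,s)=D_\rho(c)$ if $c\leq(s+1)(\rho-1)$.
\item[\textup{(iii)}] $P(c,4,4)=c$ for $c\geq13$, and $P(c,5,5)=c$ for $c\geq23$.
\item[\textup{(iv)}] $P(c,4,6)=3c/2$ for even $c\geq20$.
\item[\textup{(v)}] $P(c,4,7)=\lfloor7c/4\rfloor$ for $c\geq25$ divisible by $5$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\rho\leq3$, a linear $\rho$-hypergraph can be replaced by one with the same numbers of vertices and edges whose degrees differ by at most $1$. This is elementary for $\rho\leq2$ and is proved in \cite{AHM} for $\rho=3$. It gives (i). In (ii) the degree condition is automatic. For (iii), take the translates of $\{0,1,4,6\}$ or $\{0,1,4,9,11\}$ modulo $c$. In (iv), the case $c=20$ follows from (ii). For $c\geq22$, take the translates of $\{0,1,1',5'\}$, $\{0,2,5,8'\}$ and $\{0,7',9',10'\}$ on two copies of $\mathbb Z_{c/2}$.

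For (v) we use three standard facts \cite{Handbook}. There is a linear $4$-space on $25$ vertices, there is a resolvable one on $40$ vertices, and there is a resolvable transversal design with four groups of size $h$ for all $h\geq7$ other than possibly $10$. If $c=25$, delete all edges through a vertex $\infty$ except one, say $\{\infty,u,v,w\}$. Greedily choose three other, disjoint, edges through $u$, $v$ and $w$, and replace these vertices by $\infty$ in them. If $c=40$, take seven parallel classes.

Otherwise write $c=4h+e$ with $0\leq e\leq3$, take seven parallel classes of the transversal design, and add vertices $\infty_1,\ldots,\infty_e$. The vertex $\infty_i$ can \emph{relieve} up to seven vertices that lie in distinct edges of the $i$th class, by replacing them in those edges. We add $\lfloor7e/4\rfloor$ edges inside groups as follows.
\begin{itemize}[nosep]
\item If $e=1$, add one edge, whose vertices are relieved by $\infty_1$.
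\item If $e=2$, add an edge $E_i$ in group $i$ for $i=3,2,1$ in turn. For $i\leq2$, let $\infty_i$ relieve $E_i$ and one half of $E_3$.
\item If $e=3$, add two edges with one common vertex in group $i$ for $i=1,2$, and let $\infty_i$ relieve their seven vertices. Then add an edge in group $3$, and let $\infty_3$ relieve it and the two common vertices.
\end{itemize}
Each choice has to avoid at most two vertices of a group, so it can be made.
\end{proof}

\begin{lemma}\label{L:value}
Let $\rho\geq2$. Suppose that $J$ has sign $\pm$, that $u$ of its edges have $j_E=1$, and that the others have $j_E=j_1,\ldots,j_t$ with $2\leq j_1\leq\cdots\leq j_t$. Then $J$ has value at most
\[
D_\rho(u)+\sum_{i:\,j_i<\rho}\min\left\{k\pm j_i,\ i-1+\left\lfloor\tfrac u{\rho-j_i}\right\rfloor\right\}+\sum_{i:\,j_i\geq\rho}\left\lceil\tfrac{j_i}{k-1}\right\rceil(k\pm j_i).
\]
\end{lemma}

\begin{proof}
Begin with only the first $u$ edges. A vertex of value $h$ lies on at least $h\rho$ of them, and so gives $h$ disjoint $\rho$-sets of edges. All these sets form a linear $\rho$-hypergraph, so the value is at most $D_\rho(u)$. Now insert the other edges in order. The $i$th raises the value of each of its vertices by at most $\lceil j_i/(k-1)\rceil$. If $j_i<\rho$, it can do so only at a vertex on one of the $i-1$ edges inserted earlier, or on at least $\rho-j_i$ of the first $u$ edges.
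\end{proof}

\subsection*{Feasibility when $\alpha\neq0$}

We have $a\equiv\binom m2+\binom{k+1}2n\pmod k$ and $b\equiv\binom m2+\binom k2n\pmod{k-1}$. So the only arguments $c$ that we need are those called relevant in Table~\ref{Tab:f}. The condition on $f^-_\beta$ can fail only for $n$ near $n^-$, which is outside our range when $k=6$. Conditions with $\rho=1$ never fail.

\begin{table}[H]
\centering
\begin{tabular}{c|c|c|l|l|l}
$k$&$\alpha$&function&relevant $c$&exceptional $c$&values\\ \hline\hline
4&1&$f^-_2$&all&$1,2,3$&$0,1,3$\\
4&2&$f^+_2$&$0\bmod3$&$3$&$6$\\ \hline
5&1&$f^-_3$&$0,1,3\bmod5$&$1,3,5,6,8$&$0,1,2,4,8$\\
5&2&$f^-_2$&$0,1,3\bmod5$&$1,3$&$0,3$\\
5&2&$f^+_2$&odd&$1,3,5$&$0,7,10$\\
5&3&$f^+_3$&even&$2,4,6,8,10,12$&$0,1,8,8,14,20$\\ \hline
6&2&$f^+_2$&$3\bmod5$&$3$&$8$\\
6&3&$f^+_3$&$1\bmod5$&$1,6,11$&$0,9,17$\\
6&4&$f^+_4$&$0\bmod5$&$5,10,15,20$&$1,10,15,30$
\end{tabular}
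\caption{The exceptional values of $f^\pm_\rho$}\label{Tab:f}
\end{table}

\begin{lemma}\label{L:nonzero}
The values in Table~\ref{Tab:f} are correct, and $f^\pm_\rho(c)=\lfloor(k\pm1)c/\rho\rfloor$ for all other relevant $c$.
\end{lemma}

\begin{proof}
The second assertion follows from \eqref{E:fUpper}, \eqref{E:fLower} and Lemma~\ref{L:smallP}. With one exception, each listed value is attained by \eqref{E:fLower} or by a single edge with $j_E=\rho$. The exception is $f^+_3(10)=14$ for $k=5$. For this, enlarge each line of a Fano plane to size $6$ with new vertices, and add an edge of size $7$ containing one new vertex of each line.

For the upper bounds, apply Lemma~\ref{L:value} to each partition of $c$ into the possible edge prices $1,3,6,10,15$. The largest case is $f^+_4(20)$ with $k=6$. There the partitions with $0,1,\ldots,6$ parts equal to $3$ and no larger part give $30,28,29,24,24,21,21$, and those with a larger part give at most $23$.
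\end{proof}

\subsection*{Feasibility when $\alpha=0$}

Here the same congruences show that we need only consider pairs $(a,b)$ satisfying the restrictions in Table~\ref{Tab:core}. The restriction $5a\geq6b$ for $k=6$ expresses that $n\geq\frac1{15}\binom m2$.

\begin{table}[H]
\centering
\begin{tabular}{c|p{4.6cm}|p{9.8cm}}
$k$&restrictions&pairs with no divisible core\\ \hline\hline
4&$3\mid b$&$b=0$, $1\leq a\leq6$;\quad $b=3$, $a\leq3$;\newline $b=6$, $a\in\{0,1,2,4,5\}$;\quad $b=9$, $a\leq2$\\ \hline
5&$2\mid b$,\newline $a\equiv0,1,3\pmod5$&$b=0$, $1\leq a\leq11$;\quad $b=2$, $a\leq11$;\newline $b\in\{4,16,18\}$, $a\leq3$;\quad $b\in\{6,14\}$, $a\leq6$;\newline $b\in\{8,10,12\}$, $a\leq8$, $(a,b)\neq(6,10)$\\ \hline
6&$5\mid b$, $5a\geq6b$,\newline $a\equiv0,1\pmod3$&$b=0$, $1\leq a\leq22$, $a\neq21$;\quad $b=5$, $10\leq a\leq18$
\end{tabular}
\caption{The costs for which no divisible core exists}\label{Tab:core}
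\end{table}

\begin{lemma}\label{L:zero}
Subject to the restrictions in Table~\ref{Tab:core}, a divisible core of cost $(a,b)$ exists if and only if $(a,b)$ is not listed there.
\end{lemma}

\begin{proof}
Put $x=a-\frac{k+1}{k-1}b$. We first rule out the listed pairs. If $b=0$, then all edges have size $k-1$, and Lemma~\ref{L:value} gives $a\leq D_{k-1}(a)$. This fails for the listed $a$. For $k=6$ and $b=5$ we have $x=a-7$. Here \eqref{E:div} contradicts the first inequality of Lemma~\ref{L:pairs} when $a\in\{10,12,13\}$, and the second when $a\in\{15,16,18\}$. Next, Lemma~\ref{L:value} gives the following upper bounds.
\[
\begin{array}{c|c|l|l}
k&\text{function}&\text{arguments}&\text{bounds}\\ \hline
4&f^+_3&3,6,9&1,7,12\\
5&f^-_4&5,6,8,10,11&1,1,3,6,6\\
5&f^+_4&2,4,6,8,10,12,14,16,18&0,1,1,3,9,9,14,20,22
\end{array}
\]
By \eqref{E:div}, these rule out all the other listed pairs except $(4,6)$ and $(5,6)$ for $k=4$, and $(8,10)$ and $(3,2)$ for $k=5$.

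In a divisible core, an edge $E$ whose weight is not a multiple of $k-1$ meets at least $|E|$ other edges. Consider the first three remaining pairs, for which $-x=6,5,7$. Lemma~\ref{L:value} improves the bounds on $f^+_3(6)$ and $f^+_4(10)$ to $4$ and $6$ unless there is an edge of size $2k-1$. So the core consists of such an edge and one or two edges of size $k-1$, and the latter meet too few others. A core of cost $(3,2)$ with $k=5$ has at most five edges, so if it is divisible it has none of size $6$. It then consists of an edge of size $4$ and two marked edges, which is again impossible.

Now consider a pair that is not listed. A single edge of size $2k-1$ gives $(3,6)$ for $k=4$ and $(6,10)$ for $k=5$. For the rest we use Lemmas~\ref{L:core} and~\ref{L:smallP}.

If $x\geq0$, then in every case $x\leq P(a,k-1,k-1)$. This suffices when $b=0$ or $b\geq k-1$. The only other possibility is $k=5$, $b=2$ and $a\geq13$, where we delete three nonconcurrent edges from a $4$-regular hypergraph.

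If $x<0$, then the last assertion of Lemma~\ref{L:core} covers $b\geq12$ for $k=4$ and $b\geq20$ for $k=5$. In all the other cases $-x\leq P(b,k-1,k+1)$, where for $k=6$ disjoint edges are enough. This suffices when $a\geq k+1$. When $a=k$, the pairs are $(4,3)$, $(4,9)$, $(5,4)$, $(5,16)$, $(5,18)$ and $(6,5)$. Each has $-x>D_{k-1}(b-1)$, so no vertex is isolated, as required. The last pair is $(3,9)$ with $k=4$, for which we take the affine plane of order $3$.
\end{proof}

\subsection*{Proof of Theorem~\ref{T:explicit}}

\begin{proof}
Decreasing $z$ by $1$ adds $(k,k-1)$ to $(a,b)$ and preserves feasibility. Indeed, $f^+_\alpha(b+k-1)\geq f^+_\alpha(b)+1$, since we can add $\alpha$ concurrent edges of size $k+1$ on new vertices. Also, Lemma~\ref{L:core}(ii) gives a divisible core of cost $(k,k-1)$, which can be added disjointly. By Theorem~\ref{T:main}(ii), therefore, $\delta$ is the number of integers $z\leq U$ that are not feasible.

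When $\alpha=0$, these correspond to the pairs in Table~\ref{Tab:core} with $kb-(k-1)a=L^+$. When $\alpha\neq0$, they correspond to the pairs $(c,X)$ with $c$ exceptional in Table~\ref{Tab:f} and $f^\pm_\rho(c)<X\leq(k\pm1)c/\rho$. By \eqref{E:L}, such a pair applies when $L^-=c+kX$ for the sign $-$, and when $L^+=(k-1)X-c$ for the sign $+$. Listing these values gives Table~\ref{Tab:main}, in which a star marks a value that arises twice. For $\alpha\neq0$ we have omitted values that cannot occur because $L^+\equiv\binom m2+\beta m\pmod{\binom k2}$.
\end{proof}

\section{Conclusion}

The range of Theorem~\ref{T:explicit} ends at a natural point. Let $m\equiv1,6\pmod{15}$ be large and let $n=\frac1{15}\binom m2-12$. Then $z=U$ has $(a,b)=(0,30)$, and a divisible core of this cost consists of $30$ edges of size $7$ with every nonisolated vertex of degree $5$. Taking duals, $Z_{2,2}(m,n)=U$ if and only if there is a group divisible design with block size $5$ and type $2^{15}$. As far as we know, the existence of this design is undecided.

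The exponent $\varepsilon$ in Theorem~\ref{T:main} is small, and we have not computed or optimised it. We have not settled whether the same formula holds for all $n\geq m^{1+\gamma}$, for each fixed $\gamma>0$ and large $m$. That would require the existence of linear $k$-spaces of all admissible orders $m\geq k^{2+o(1)}$. Our switches take place in a projective space of dimension at least four over a field with at least $k$ elements, so they cannot reach this range. We have also not treated small values of $m$, or the numbers $Z_{2,t}(m,n)$ with $t\geq3$.

\end{document}
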